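# Normal approximation for Max-Cut and Max-K-SAT on sparse random instances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem, with asymptotically linear variance, for the maximum cut of the Erdős–Rényi graph $G(n,c/n)$, for every $c>0$. We prove the same for the optimum of random Max-$K$-SAT and for the ground state energy of the diluted $\pm1$ spin glass, at every density at which a positive fraction of the constraints must be violated. The constraints are unweighted, and no decay of correlations is assumed. We also show that the limiting optimum is a continuously differentiable function of the density. In particular, the backbone of random $K$-SAT does not jump at the satisfiability threshold. The main step is a dichotomy for vertices of very large degree: in an optimal solution they are either frozen, or behave like free spins at a positive temperature.

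## 1. Introduction

Stein's method deduces the distribution of a statistic from its response to small perturbations. Chen and Röllin (2010) formalised this principle through Stein couplings. Their last application concerns the subcritical Erdős–Rényi graph, where a perturbation affects only a few small components. Optimisation problems on supercritical graphs are different, because one new edge may rearrange a positive fraction of the optimal solution. Their optimal values are nevertheless widely believed to be asymptotically normal; see Chatterjee (2014, Section 5) and Cao (2021).

The known results for sparse random graphs concern models with a replica symmetric description. Cao (2021) proved a general central limit theorem under long-range independence. Glasgow, Kwan, Sah and Sawhney (2024) treated the matching number, A. Chatterjee et al. (2024) the logarithm of the number of solutions of random 2-SAT, and Coja-Oghlan et al. (2026) the Ising free energy. For fully connected Gaussian spin glasses in an external field, Chen, Dey and Panchenko (2017) obtained a central limit theorem at all temperatures.

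Max-Cut and Max-$K$-SAT are the standard problems for which replica symmetry is expected to fail. Their first order behaviour has been studied extensively. Coppersmith, Gamarnik, Hajiaghayi and Sorkin (2004) analysed the phase transitions, Bayati, Gamarnik and Tetali (2013) proved the law of large numbers, and Dembo, Montanari and Sen (2017) found the large degree asymptotics of Max-Cut. The Mézard–Parisi formula for related free energies was recently proved by OpenAI (2026) and Panchenko (2026). To our knowledge, neither the limit law of the fluctuations nor the convergence of the rescaled variance was known at general densities. We establish both, without using the Mézard–Parisi formula.

### 1.1. The three problems

A *constraint* on $[n]=\{1,\dots,n\}$ is a tuple $e=(\theta;i_1,\dots,i_K)$, where $i_1,\dots,i_K\in[n]$ and $\theta\subset\{\pm1\}^K$ belongs to a fixed list $\Theta$. A configuration $\sigma\in\{\pm1\}^n$ *violates* $e$ if $(\sigma_{i_1},\dots,\sigma_{i_K})\in\theta$. We consider three lists.

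- **Max-Cut:** $K=2$, and $\Theta$ has the single element $\{\sigma_1=\sigma_2\}$.
- **The $\pm1$ spin glass:** $K=2$, and $\Theta$ consists of $\{\sigma_1=\sigma_2\}$ and $\{\sigma_1\ne\sigma_2\}$.
- **Max-$K$-SAT:** $K\ge2$, and $\Theta$ consists of all singletons.

For a finite multiset $G$ of constraints, let $-H_G(\sigma)$ be the number violated by $\sigma$, and put
$$F(G)=\max_\sigma H_G(\sigma),\qquad U(G)=-F(G).$$
Let $G_{n,m}$ consist of $m$ independent uniform constraints. Throughout, $\alpha_n\to\alpha\in(0,\infty)$ and $G_n=G_{n,M_n}$, where $M_n$ is an independent Poisson variable with mean $\alpha_nn$. The multiplicities $\eta_e$ in $G_n$ are then independent Poisson variables with mean $\mu_n=\alpha_nn^{1-K}/|\Theta|$.

A set $T$ of constraints is a *forest* if its vertex–constraint incidence multigraph has no cycle, and a *tree* if it is also connected. We write $\nabla_eZ(G)=Z(G+e)-Z(G)$, and $\nabla_S$ for the iterated difference along a multiset $S$.

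### 1.2. An outline of our approach

The low degree terms in the orthogonal expansion of $F(G_n)$ are centred counts of forests, as in Janson (1994). If only trees contribute, a Stein coupling for decomposable random variables gives normality. To eliminate the other forests, we show that the mean cost of planting a tree is unaffected when the law of $G_n$ is tilted.

Trees already occur in $G_n$ with positive density, so we can perturb their energies. Convexity bounds the effect of such a perturbation from below. The interpolation method of Guerra and Toninelli (2002), Franz and Leone (2003) and Bayati, Gamarnik and Tetali (2013) bounds it from above, in the form given by Aizenman, Sims and Starr (2003). A similar two-sided argument proves differentiability of the Parisi formula (Panchenko, 2008), and Salez (2016) used interpolation to obtain concavity in the degree distribution.

Our constraints have unit weight, so this comparison determines costs only up to an error of order one. The new part of the argument removes that error by means of vertices of very large degree, which we call *hubs*. If hubs are frozen, they can be used to build a switch that controls many copies of a tree, and the error is divided among the copies. If they are not frozen, we prove that they follow the random energy model of Derrida (1981) exactly. Their entropy then provides the continuous parameter that the problem lacks.

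Section 2 states the results. Section 3 introduces the two tools, and Section 4 applies them to the three problems. The remaining proofs are in Section 5.

## 2. Main results

Fix one of the three problems. Let $u(\alpha)=\lim_n\mathbb EU(G_n)/n$; the existence of this limit is reproved in Section 5.2.

**Theorem 2.1.** *The function $u$ is continuously differentiable on $(0,\infty)$. If $e$ is an independent uniform constraint, then $\mathbb E\nabla_eU(G_n)\to u'(\alpha)$.*

**Theorem 2.2.** *There is $\varsigma=\varsigma(\alpha)\in[0,\infty)$, positive if and only if $u(\alpha)>0$, such that the following hold, with $Z_1,Z_2$ independent standard normal variables.*

*(i) We have*
$$n^{-1/2}\bigl(U(G_n)-\mathbb EU(G_n),\;M_n-\alpha_nn\bigr)\longrightarrow\bigl(\varsigma Z_1+u'(\alpha)\sqrt\alpha\,Z_2,\;\sqrt\alpha\,Z_2\bigr).$$

*(ii) If $m_n/n\to\alpha$, then $n^{-1/2}\bigl(U(G_{n,m_n})-\mathbb EU(G_{n,m_n})\bigr)\to\varsigma Z_1$.*

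*In both cases the convergence holds in distribution and with second moments.*

By Coppersmith et al. (2004), $u(\alpha)>0$ if and only if $\alpha>1/2$ for Max-Cut, and if and only if $\alpha>1$ for Max-2-SAT. For general $K$, the first moment bound gives $u(\alpha)>0$ when $\alpha>2^K\log2$.

**Corollary 2.3.** *For every $c>0$ there is $s_c>0$ such that $\operatorname{Var}\mathrm{MaxCut}(G(n,c/n))\sim s_c^2n$ and*
$$\frac{\mathrm{MaxCut}(G(n,c/n))-\mathbb E\,\mathrm{MaxCut}(G(n,c/n))}{s_c\sqrt n}\longrightarrow \mathrm N(0,1).$$
*For $c>1$ the same holds for the uniform graph with $\lfloor cn/2\rfloor$ edges, with $\varsigma(c/2)$ in place of $s_c$.*

*Proof.* The maximum cut of $G_n$ is $M_n-U(G_n)$. Choose $\alpha_n$ with $1-e^{-2\alpha_n/n}=c/n$. Erasing loops and repeated edges turns $G_n$ into $G(n,c/n)$, and changes the maximum cut by $O(1)$ in $L^2$. Hence the limit theorem holds with $s_c^2=\varsigma^2+\alpha(1-u'(\alpha))^2$ at $\alpha=c/2$. This is positive, because $\varsigma=0$ forces $u(\alpha)=0$ and so $u'(\alpha)=0$. For a fixed number of edges, redraw loops and repetitions, which again costs $O(1)$ in $L^2$. ∎

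The *backbone* of a formula is the set of variables that take the same value in all optimal assignments. Let $b_n$ be the fraction of variables in the backbone of $G_n$.

**Corollary 2.4.** *For Max-$K$-SAT, $\mathbb Eb_n^K\to2^Ku'(\alpha)$. The limit is continuous in $\alpha$ and vanishes whenever $u(\alpha)=0$, in particular at the satisfiability threshold.*

*Proof.* A new clause raises $U$ exactly when each of its literals is false in all optimal assignments. This has conditional probability $(b_n/2)^K$. Now use Theorem 2.1 and $u\ge0$. ∎

Monasson et al. (1999) predicted that the backbone jumps at the threshold for $K\ge3$. Corollary 2.4 shows that it does not, when $n\to\infty$ is taken first. The corollary says nothing about frozen variables within a single cluster of solutions.

Both theorems follow from the next one. Call a sequence $Y_n=Y_n(G_n)$ *insensitive* if it is invariant under permutations of $[n]$, is bounded in $L^2$, and satisfies $\mathbb E|Y_n(G_n+T)-Y_n(G_n)|\to0$ for every fixed forest $T$.

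**Theorem 2.5.** *For every forest $T$ there is a number $b(T)$, depending only on $T$ and $\alpha$, such that for every insensitive sequence,*
$$\mathbb E\bigl[Y_n\{F(G_n+T)-F(G_n)\}\bigr]-b(T)\,\mathbb EY_n\longrightarrow0 .$$

**Remark 2.6.** The proof gives no rate of convergence. It also does not cover the independence number, for which a vertex of large degree is almost never used and cannot serve as a hub.

## 3. Couplings

### 3.1. Landscapes

A *block* is a real function of finitely many spins, called its *ports*. We write $\psi\oplus\chi$ for the sum of two blocks placed on disjoint ports. A function that also depends on some *inner* spins defines a block by maximising over the inner spins.

A *landscape* is a real map $\Lambda$ on the blocks with ports in $\mathbb N$ such that
$$\Lambda(0)=0,\qquad\Lambda(\psi+c)=\Lambda(\psi)+c,\qquad\Lambda(\psi\vee\chi)=\Lambda(\psi)\vee\Lambda(\chi)$$
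for all constants $c$. The basic example, for an energy $H$ and vertices $i_1,i_2,\dots$, is
$$\Lambda(\psi)=\max_\sigma\{H(\sigma)+\psi(\sigma_{i_1},\sigma_{i_2},\dots)\}-\max_\sigma H(\sigma).\tag{3.1}$$
Landscapes are monotone and 1-Lipschitz in the supremum norm. They form a compact metrisable space under pointwise convergence. Adding a block $\chi$ gives the landscape $\Lambda^\chi=\Lambda(\chi+\cdot\,)-\Lambda(\chi)$.

**Definition 3.1.** A random landscape is *stable* if it is exchangeable and if, for every block $\chi$, the restrictions of $\Lambda^\chi$ and $\Lambda$ to the ports not used by $\chi$ have the same law. Its *slope* is $\ell(\psi)=\mathbb E\Lambda(\psi)$.

This is a zero temperature form of the stochastic stability of Aizenman and Contucci (1998). It implies that slopes are additive:
$$\ell(\psi\oplus\chi)=\ell(\psi)+\ell(\chi).\tag{3.2}$$

### 3.2. Gadgets

Fix $\varepsilon\in(0,1)$ with $\alpha K^3(\varepsilon+\sqrt\varepsilon)<1$. Let $I_n=\{i\in[n]:i\le\varepsilon n\}$ and $V_n=[n]\setminus I_n$. Let $\Gamma_n$ be the instance on $[n]$ formed by the constraints of $G_n$ that meet $I_n$.

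A *gadget* $T$ is a finite forest, possibly with isolated vertices, in which each vertex is declared to be inner or a port, and every constraint contains an inner vertex. We write $h_T$ for its energy.

A *placement* $\iota$ of $T$ is an injection that sends inner vertices to $I_n$ and ports to $V_n$. It is a *copy* if the constraints of $\Gamma_n$ meeting its image are exactly those of $\iota T$. Let $A_\iota$ be the event that no constraint of $\Gamma_n$ meets the image. Its probability is bounded away from zero.

A *weight* is an insensitive, non-negative, uniformly bounded sequence with $\mathbb EY_n=1$.

**Proposition 3.2.** *There is a stable landscape, depending only on $\alpha$ and $\varepsilon$, whose slope $\ell^*$ has the following properties. Below, $T$ is any gadget and $v$ is any real function of its spins.*

*(a) There are probability laws $\pi_T$ on the spins of $T$ such that $\pi_{T\oplus T'}=\pi_T\otimes\pi_{T'}$ and*
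$$\pi_T(v)\le\ell^*(h_T+v)-\ell^*(h_T).$$

*(b) For every weight and every subsequence, there are a further subsequence and a stable landscape with slope $\ell$ such that*
$$\ell(h_T)=\lim\mathbb E\bigl[Y_n\{F(G_n+\iota T)-F(G_n)\}\bigm|A_\iota\bigr],\tag{3.3}$$
$$\ell(h_T)-\ell(h_T-v)\le\ell^*(h_T+v)-\ell^*(h_T).\tag{3.4}$$

Replacing $v$ by $-v$ shows that (3.4) is symmetric in $\ell$ and $\ell^*$.

### 3.3. Hubs

**Construction 3.3.** *Let $\psi^+,\psi^-$ be blocks on the same ports, and let $\psi_i^\pm$ be their copies on disjoint groups of ports. Let $J_i$ be independent uniform signs, and let $D$ be an independent uniform subset of $[L]$. A hub of size $L$ is an inner spin $g$ with energy $\sum_{i\in D}\psi_i^{gJ_i}$.*

For $r$ independent hubs on disjoint ports, let $\mathsf h_g$ be their total energy when the hub spins equal $g\in\{\pm1\}^r$.

**Proposition 3.4.** *For every stable landscape with slope $\ell$ and every pair $\psi^\pm$, there are random variables $\beta\in[0,\infty]$ and $\xi(\psi)$, one for each block $\psi$, with the following properties.*

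*(a) $\mathbb E\xi(\psi)=\ell(\psi)$. Moreover $\xi$ is monotone, $\xi(0)=0$ and $\xi(\psi+c)=\xi(\psi)+c$.*

*(b) For blocks $\psi_g$, $g\in\{\pm1\}^r$, on ports not used by the hubs,*
$$\lim_{L\to\infty}\mathbb E\Bigl[\ell\bigl(\max_g(\psi_g+\mathsf h_g)\bigr)-\ell\bigl(\max_g\mathsf h_g\bigr)\Bigr]=\mathbb E\Bigl[\frac1\beta\log\Bigl(2^{-r}\sum_ge^{\beta\xi(\psi_g)}\Bigr)\Bigr].\tag{3.5}$$
*The last bracket means $2^{-r}\sum_g\xi(\psi_g)$ if $\beta=0$, and $\max_g\xi(\psi_g)$ if $\beta=\infty$.*

*(c) Almost surely, $\xi(\psi^+)=\xi(\psi^-)$ on $\{\beta>0\}$, and $\xi(\psi^+\vee\psi^-)=\xi(\psi^+)$ on $\{\beta=\infty\}$.*

## 4. Applications

Let $\ell$ and $\ell^*$ be as in Proposition 3.2, and put $\Delta=\ell-\ell^*$. This functional is additive and ignores additive constants.

**Theorem 4.1.** *In each of the three problems, $\Delta(h_T)=0$ for every gadget $T$.*

In Max-Cut, a path of two edges through a new inner vertex acts exactly as the constraint that forbids $\sigma_1\ne\sigma_2$. We may therefore allow both kinds of edges in gadgets, and treat Max-Cut and the spin glass together.

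Call $\psi^\pm$ *native* if these are the blocks obtained from a gadget by fixing one inner spin $y$ to $\pm1$. A hub made from a native pair is a gadget. Indeed, it is obtained by gluing copies of that gadget at $y$, reversing the sign of $y$ in the copies with $J_i=-1$. Attaching such hubs at inner vertices of another gadget again gives a gadget.

### 4.1. The temperature of a hub

Let $T_L$ be a fixed gadget with hubs of size $L$ attached, and let $v$ depend only on the hub spins. Let $R(s)$ and $R^*(s)$ be the limits (3.5) for $h_{T_L}+sv$, computed with $\ell$ and $\ell^*$. Apply (3.4) and Proposition 3.2(a) to $\pm sv$, average over the hubs, and let $L\to\infty$ and then $s\downarrow0$. If $R$ and $R^*$ are differentiable at $0$, this gives
$$R'(0)=(R^*)'(0)=\lim_{L\to\infty}\mathbb E\,\pi_{T_L}(v).\tag{4.1}$$

**Lemma 4.2.** *For every native pair, the variables $\beta$ and $\beta^*$ associated with $\ell$ and $\ell^*$ are almost surely equal to one and the same constant.*

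*Proof.* Let $T_L$ be a single constraint on $K$ hubs, and let $v$ indicate that it is violated. Let $q\in(0,1)$ be the fraction of patterns that violate it. By (3.5) and dominated convergence,
$$R'(0)=\mathbb Ep(\beta),\qquad p(\beta)=\frac{qe^{-\beta}}{1-q+qe^{-\beta}} .$$
For two independent copies of $T_L$ and the product of their indicators, the derivative is $\mathbb Ep(\beta)^2$. By (4.1) and the product property of $\pi$,
$$\mathbb Ep(\beta)^2=\mathbb Ep(\beta^*)^2=(\mathbb Ep(\beta^*))^2=(\mathbb Ep(\beta))^2 .$$
Since $p$ is strictly decreasing on $[0,\infty]$, the claim follows. ∎

### 4.2. Frozen hubs

A *pinned gadget* is a gadget in which the values of some inner spins have been fixed.

**Lemma 4.3.** *Suppose that $\beta=0$ for some native pair. Then changing the value of a pinned spin in a pinned gadget does not change $\Delta$.*

*Proof.* We first extend (3.4) to pinned gadgets. Attach a hub to each of the $r$ pinned vertices and release them. Apply (3.4) to $v\cdot1\{g=g_0\}$, where $g_0$ is the pinned pattern. By (3.5) with $\beta=0$, the limit as $L\to\infty$ is $2^{-r}$ times (3.4) for the pinned gadget.

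Now let $x$ be a pinned vertex of degree $d$, and let $S_\pm$ be the energies for its two values. Release $x$, and glue $k$ copies of the resulting pinned gadget at $x$. Call the energy $h_0$, and put
$$h_j=h_0+j\,1\{\sigma_x=+1\},\qquad j\in\mathbb Z .$$
Up to a constant, $h_j$ is the energy of a pinned gadget. To see this, attach $|j|$ constraints to $x$ whose other vertices are new and suitably pinned. Hence
$$\ell(h_j)-\ell(h_{j-1})\le\ell^*(h_{j+1})-\ell^*(h_j).$$
All these increments lie in $[0,1]$. Summing over $-kd<j\le kd$ gives $\Delta(h_{kd})-\Delta(h_{-kd})\le1$.

Flipping $x$ changes $h_0$ by at most $kd$. So $\sigma_x=\pm1$ is optimal for $h_{\pm kd}$, and (3.2) gives $\Delta(h_{\pm kd})=k\Delta(S_\pm)$. Letting $k\to\infty$ yields $\Delta(S_+)\le\Delta(S_-)$. The reverse inequality follows by exchanging $\ell$ and $\ell^*$. ∎

### 4.3. Max-K-SAT

*Proof of Theorem 4.1 for Max-$K$-SAT.* Suppose first that $\beta=0$ for some native pair. To each inner vertex $x$ of $T$ attach $\deg(x)$ new clauses, each containing $x$ positively and $K-1$ new inner vertices. Pin the new vertices so that they satisfy these clauses. The energy is then still $h_T$.

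By Lemma 4.3 we may change the pins so that the new clauses become unit clauses. It is then optimal to set every inner spin of $T$ to $+1$. Thus $\Delta(h_T)$ equals $\Delta$ of $T$ with all its inner spins pinned to $+1$. Split each pinned vertex into pinned leaves, one for each clause. Every clause now has a pinned leaf of its own, and we may change that leaf to satisfy the clause. Hence $\Delta(h_T)=\Delta(0)=0$.

Suppose next that $\beta>0$ for every native pair. For $t=\pm1$, a single clause with one inner vertex gives the native pair
$$\psi^+=0,\qquad\psi^-=-1\{\sigma_1=\dots=\sigma_{K-1}=t\}=\max_{i<K}\bigl(-1\{\sigma_i=t\}\bigr).$$
By Proposition 3.4(c), $\ell(\psi^-)=0$, so $\Lambda(\psi^-)=0$ almost surely. Hence at most $K-2$ ports $i$ have $\Lambda(-1\{\sigma_i=t\})<0$. By exchangeability, almost surely none has.

By (3.2), it follows that $\Lambda\bigl(-\sum_{i\le p}1\{\sigma_i\ne t_i\}\bigr)=0$ almost surely, for every pattern $(t_1,\dots,t_p)$. Every pattern is thus available at no cost, that is, $\Lambda(\psi)=\max\psi$ for all $\psi$. The same argument applies to $\ell^*$, so $\Delta=0$. ∎

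### 4.4. Max-Cut and the spin glass

**Lemma 4.4.** *Let $y$ be an inner vertex of degree at most two in a gadget $T$, and let $\psi^\pm$ be the corresponding native pair. Then $\Delta(h_T)=\Delta(\psi^+)$.*

*Proof.* The block of $T$ is $\psi^+\vee\psi^-$, and $|\psi^+-\psi^-|\le2$. We use hubs made from this very pair.

If $\beta=\infty$, Proposition 3.4(c) gives $\ell(h_T)=\ell(\psi^+)$ and $\ell^*(h_T)=\ell^*(\psi^+)$.

If $\beta=0$, attach two pinned leaves to $y$. When they favour opposite values of $y$, the block is $(\psi^+\vee\psi^-)-1$. When both favour $+1$, it is $\psi^+$. Lemma 4.3 gives the claim.

If $0<\beta<\infty$, join $y$ by edges to $2j$ hubs. Suppose that the hub spins $g$ are such that $i$ of these edges favour $\sigma_y=+1$. Maximising over the other inner spins gives
$$\psi_g=\begin{cases}\psi^+-(2j-i),&i>j,\\ (\psi^+\vee\psi^-)-j,&i=j,\\ \psi^--i,&i<j.\end{cases}$$
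Take $v=1\{i=j\}$. Since $\xi(\psi^+)=\xi(\psi^-)$, formula (3.5) gives
$$R'(0)=\mathbb E\,\frac{z_jW}{1+z_jW},$$
where
$$W=e^{\beta\{\xi(\psi^+\vee\psi^-)-\xi(\psi^+)\}}\in[1,e^{2\beta}],\qquad z_j=\frac{\binom{2j}{j}e^{-\beta j}}{2\sum_{i<j}\binom{2j}{i}e^{-\beta i}} .$$
The numbers $z_j$ are positive. They tend to zero, because $\binom{2j}{j-t}/\binom{2j}{j}\to1$ for each fixed $t$. By Lemma 4.2 they are the same for $\ell$ and $\ell^*$.

The function $z\mapsto\mathbb E\,zW/(1+zW)$ is analytic near $0$, and by (4.1) it agrees with its counterpart for $\ell^*$ at every $z_j$. So $W$ and $W^*$ have the same moments and, being bounded, the same law. Finally, $\mathbb E\log W=\beta\{\ell(h_T)-\ell(\psi^+)\}$, and likewise for $W^*$. ∎

*Proof of Theorem 4.1 for Max-Cut and the spin glass.* We use induction on the number of edges, the case of no edges being trivial.

Delete an edge $ab$ of $T$, and write what remains as $T_a\oplus T_b$ with $a\in T_a$ and $b\in T_b$. Replace $ab$ by a path $ayb$ through a new inner vertex, choosing the two edge types so that the block of $T$ is unchanged. Fixing $\sigma_y=+1$ produces a block $\psi_a\oplus\psi_b$. Here $\psi_a$ comes from $T_a$ together with the pendant edge $ay$ and its pinned end, and similarly for $\psi_b$.

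A pendant edge whose end is a free inner vertex does not alter a block. Three applications of Lemma 4.4 therefore give
$$\Delta(h_T)=\Delta(\psi_a)+\Delta(\psi_b)=\Delta(h_{T_a})+\Delta(h_{T_b})=0 .\qquad∎$$

## 5. Proofs of main results

### 5.1. Preliminaries

We use the Mecke formula and the Poincaré inequality $\operatorname{Var}Z\le\sum_e\mu_n\mathbb E(\nabla_eZ)^2$ for Poisson processes; see Last and Penrose (2018).

Put $\kappa=\alpha(1-\varepsilon)^{K-1}$. For a block $\psi$ with port set $V$, let
$$f(\psi)=\mathbb E\max_\sigma\{\psi(\sigma)+H_{G'}(\sigma)\},$$
where $G'$ consists of a Poisson number, with mean $\kappa|V|$, of uniform constraints on $V$. Let $|\psi|=\|\psi\|_\infty+|V|$.

**Lemma 5.1.** *We have $|f(\psi\oplus\chi)-f(\psi)|\le C|\chi|$ and $f(\psi\oplus\chi)\ge f(\psi)+f(\chi)$.*

*Proof.* Adding $p$ ports changes the intensity of $G'$ by $O(p)$ in total variation. This gives the first bound.

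For the second, note that adding a constraint $e$ to any energy $H$ lowers the maximum by
$$\int_0^11\{\text{every }\sigma\in\mathcal S_t\text{ violates }e\}\,dt,\qquad\mathcal S_t=\{\sigma:H(\sigma)\ge\max H-t\}.$$
Let the vertices of $e$ be independent with law $\rho$, and let its type be uniform. The mean of the integrand is then as follows.

- For Max-Cut it is $\sum_Q\rho(Q)^2$, where $Q$ runs over the classes of the relation "$\sigma_i=\sigma_j$ on $\mathcal S_t$".
- For the spin glass it is $\frac12\sum_Q\rho(Q)^2$, for the relation "$\sigma_i\sigma_j$ is constant on $\mathcal S_t$".
- For Max-$K$-SAT it is $(\rho\{i:\sigma_i\text{ is constant on }\mathcal S_t\}/2)^K$.

Each is convex in $\rho$. Now interpolate linearly from the intensity that defines $f(\psi)+f(\chi)$ to the one that defines $f(\psi\oplus\chi)$. The uniform law on the union of the two port sets is the size-weighted average of the two uniform laws. By convexity, the derivative of the expected maximum is non-negative. ∎

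Let $\mathcal T$ be the set of isomorphism classes of connected gadgets. The *size* of a component is its number of vertices plus its number of constraints.

**Lemma 5.2.** *For $T\in\mathcal T$, the number of components of $\Gamma_n$ isomorphic to $T$, divided by $n$, converges in $L^2$ to some $\rho_T>0$. The expected total size of the components outside a finite family $\mathcal T_0$ is at most $\delta(\mathcal T_0)n+o(n)$, where $\delta(\mathcal T_0)\to0$ as $\mathcal T_0\uparrow\mathcal T$.*

*Proof.* The exploration of the component of a given vertex converges to a branching process with two types, inner vertices and ports. Its mean matrix is bounded by $\alpha K^3\begin{pmatrix}\varepsilon&1\\ \varepsilon&\varepsilon\end{pmatrix}$, so it is subcritical. Every connected gadget occurs with positive probability.

This gives convergence of the means. It also gives the last assertion, by the Cauchy–Schwarz inequality, since degrees are bounded in $L^2$. One constraint changes a component count by at most $K$, so the variances are $O(n)$. ∎

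**Lemma 5.3.** *Let $V^0$ be a set of boundedly many vertices. Let $Z(G,\iota)$ be uniformly bounded, and invariant under relabellings that preserve $I_n$ and fix $V^0$ pointwise. For a placement $\iota$ of a gadget $T$ that avoids $V^0$,*
$$\mathbb E[Z(G_n+\iota T,\iota)\mid A_\iota]=\mathbb E\bigl[\operatorname{Av}_{\iota'}Z(G_n,\iota')\bigr]+o(1),$$
*where the average is over the copies $\iota'$ of $T$ that avoid $V^0$.*

*Proof.* The left side equals $\mathbb E[Z(G_n,\iota)\mid\iota\text{ is a copy}]$. By symmetry, this is $\mathbb E\sum_{\iota'}Z(G_n,\iota')/\mathbb EN$, where $N$ is the number of such copies. If $T$ has $k$ components, then $N/n^k$ is bounded, and it converges in probability to a positive constant by Lemma 5.2. Hence $N/\mathbb EN\to1$ in $L^1$. ∎

### 5.2. Proof of Proposition 3.2

**Step 1: the law of large numbers.** Let $\gamma_n$ be the block on $V_n$ obtained by maximising $H_{\Gamma_n}$ over the spins in $I_n$. It is the direct sum of the blocks of the components of $\Gamma_n$. The remaining constraints of $G_n$ are independent of $\Gamma_n$ and uniform on $V_n$, and their number is Poisson with mean $\kappa|V_n|+o(n)$. By the Poincaré inequality,
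$$F(G_n)=f(\gamma_n)+o(n)\quad\text{in }L^1.\tag{5.1}$$

Let $P_t$ be the direct sum of independent Poisson numbers, with means $t\rho_T$, of the blocks $h_T$, $T\in\mathcal T$. By Lemma 5.1, $\mathbb Ef(P_t)$ is superadditive, so $\mathbb Ef(P_t)/t$ has a limit $-u(\alpha)$. By Lemma 5.2, $\gamma_n$ and an independent $P_n$ differ by components of expected total size $o(n)$. Hence $F(G_n)/n\to-u(\alpha)$ in $L^1$.

**Step 2: the reference landscape.** Enumerate the blocks with rational values as $\chi_1,\chi_2,\dots$, with $\chi_1$ the zero function on one port. Let $C_N$ be the direct sum of $k_j$ copies of $\chi_j$ for $j\le r$, where the $k_j$ are independent and uniform on $\{r+1,\dots,2r\}$. Here $r=r(N)\to\infty$ so slowly that $|C_N|=o(N)$. We use the following property.

$(*)$ Shifting finitely many $k_j$ by fixed amounts changes the law of $C_N$ by $o(1)$ in total variation.

Let $\Xi_N=P_{tN}\oplus C_N$, with $t$ uniform on $[0,1]$. Along a subsequence, the limit
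$$\lambda(\chi)=\lim\mathbb E[f(\Xi_N\oplus\chi)-f(\Xi_N)]$$
exists for every rational block, and so for every block. By Lemma 5.1, $\lambda\ge f$ and $|\lambda(\chi)|\le C|\chi|$. By $(*)$, $\lambda$ is additive. Integrating the derivative of $t\mapsto\mathbb Ef(P_t\oplus C_N)$ over $[0,N]$ gives
$$\sum_{T\in\mathcal T}\rho_T\lambda(h_T)=\lim\frac{\mathbb Ef(P_N\oplus C_N)-\mathbb Ef(C_N)}N=-u(\alpha).$$
Thus $\lambda(\gamma_n)=F(G_n)+o(n)$ in $L^1$.

Consider the landscape (3.1) of the energy $\Xi_N+H_{G'}$, read at independent uniform choices among the ports of the $k_1$ copies of $\chi_1$. Let $\Lambda^*$ be a limit in law along a further subsequence. Placing $\chi_j$ on $p$ of these ports lowers $k_1$ by $p$ and raises $k_j$ by one. By $(*)$, $\Lambda^*$ is stable, and its slope on blocks with $p$ ports is $\ell^*(\chi)=\lambda(\chi)-p\lambda(\chi_1)$.

**Step 3: local statistics.** Let $\sigma$ be any random configuration with $H_{G_n}(\sigma)\ge F(G_n)-O(1)$. We claim that
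$$\operatorname{Av}_\iota v(\sigma\circ\iota)\le\ell^*(h_T+v)-\ell^*(h_T)+o_{\mathbb P}(1),\tag{5.2}$$
where the average is over the copies of $T$.

For small $\delta>0$, with high probability there are $\lfloor\delta n\rfloor$ disjoint copies of $T$. Given $G_n$ and $\sigma$, choose such a family uniformly at random. By symmetry among isomorphic components, each member is uniform among all copies. Add $v$ to the energy on each chosen copy. Let $F^+$ be the new maximum, and let $\gamma_n^+$ be the new version of $\gamma_n$. Arguing as for (5.1), and using $f\le\lambda$,
$$F(G_n)-O(1)+\sum_{\iota\text{ chosen}}v(\sigma\circ\iota)\le F^+\le\lambda(\gamma_n^+)+o(n).$$
By additivity of $\lambda$, the right side is
$$F(G_n)+\delta n\{\ell^*(h_T+v)-\ell^*(h_T)\}+o(n).$$
All errors are in $L^1$, so averaging over the chosen family gives (5.2).

To prove (a), let $\sigma$ be optimal. Along a subsequence, Lemma 5.2 and (5.2) hold almost surely, for all $T$ and all rational $v$. Fix such a realisation. Along a further subsequence, the empirical laws of $\sigma\circ\iota$ converge to limits $\pi_T$. The product property holds because all but a vanishing fraction of the pairs of copies of $T$ and $T'$ are disjoint.

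**Step 4: the tilted landscape.** Let $Y_n$ be a weight. Under the measure $Y_n\,d\mathbb P$, consider the landscape (3.1) of $H_{G_n}$, read at independent uniform choices among the vertices of $V_n$ that are isolated in $\Gamma_n$. Along a subsequence it converges in law to an exchangeable landscape $\Lambda_0$. Put $\ell_0=\mathbb E\Lambda_0$.

Write $F(G+\iota h)$ for the maximum of $H_G(\sigma)+h(\sigma\circ\iota)$. Lemma 5.3, applied to gadgets without constraints, gives $\mathbb E[Y_n\mid A_\iota]\to1$ and
$$\ell_0(h)=\lim\mathbb E\bigl[Y_n\{F(G_n+\iota h)-F(G_n)\}\bigm|A_\iota\bigr]$$
for every function $h$ of inner spins and ports.

Let $\chi$ be a block with a fixed placement $\iota_0$. Apply Lemma 5.3 to a gadget $T$ and each of the functions
$$1_{A_{\iota_0}},\qquad Y_n1_{A_{\iota_0}}\{F(G+\iota_0\chi)-F(G)\},\qquad Y_n1_{A_{\iota_0}}\{F(G+\iota_0\chi)-F(G+\iota_0\chi-\iota v)\}.$$
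By insensitivity, $Y_n(G_n+\iota T)$ may be replaced by $Y_n(G_n)$. The first two functions then give
$$\ell_0(\chi\oplus h_T)=\ell_0(\chi)+\ell_0(h_T).\tag{5.3}$$
In the third function, the difference in braces is at most $v(\sigma\circ\iota)$, where $\sigma$ is a maximiser for $G+\iota_0\chi$. So (5.2) gives
$$\ell_0(\chi\oplus h_T)-\ell_0(\chi\oplus(h_T-v))\le\ell^*(h_T+v)-\ell^*(h_T).\tag{5.4}$$

Finally, let $\Lambda$ be a subsequential limit in law of $\Lambda_0^{C_N}$, restricted to the ports not used by $C_N$. It is stable by $(*)$. Taking $\chi=C_N$ in (5.3) and (5.4) gives (3.3) and (3.4). ∎

### 5.3. Proof of Proposition 3.4

We first characterise the Gumbel law, in the spirit of Ruzmaikina and Aizenman (2005). Write $[\Psi]$ for the class of a distribution function modulo translations, with the quotient of the Lévy metric.

**Lemma 5.4.** *Let $\Psi$ be a random distribution function. Suppose that $[\prod_{a\le k}\Psi(\cdot-w_a)]$ has the law of $[\Psi]$ for all $k\ge1$ and all real $w_1,\dots,w_k$. Then almost surely either $\Psi$ is degenerate, or $\Psi(x)=\exp(-e^{-\beta(x-x_0)})$ for some $x_0$ and some $\beta\in(0,\infty)$.*

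*Proof.* Let $N=-\log\Psi$, and $x_j=\inf\{x:N(x)\le2^{-j}\}$ for $j\in\mathbb Z$. Invariance under $N\mapsto2N$ shows that the gaps $x_{j+1}-x_j$ form a stationary sequence. By the ergodic theorem, either they all vanish, in which case $\Psi$ is degenerate, or $\liminf_{|j|\to\infty}x_j/j>0$. Condition on the second event, which the given maps preserve. Then $0<N(x)\le Ce^{C|x|}$ for a random constant $C$.

The law of $[\Psi]$ is invariant under $N\mapsto\sum_ap_aN(\cdot-w_a)$ for finitely many positive integer weights $p_a$. Multiplication by a positive integer is invertible, so rational weights are also allowed. By truncation, the law is invariant under
$$N\mapsto\tilde N=\sum_{j\in\mathbb Z}t^{j^2}N(\cdot-jh),\qquad t\in(0,1)\text{ rational},\ h>0.$$
The Cauchy–Schwarz inequality gives $\tilde N(x)^2\le t^{-2}\tilde N(x-h)\tilde N(x+h)$ for all $x$. Hence $N$ satisfies the same inequality almost surely.

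Let $t\uparrow1$, for all rational $h$. It follows that the monotone function $\log N$ is convex. The gaps are therefore non-decreasing in $j$. Being stationary, they are constant, and so $\log N$ is affine. ∎

**Step 1: infinitely many branches.** Let $\Lambda_0$ be the given stable landscape. Divide its ports into infinitely many *ordinary* ports and infinitely many groups carrying the blocks $\psi_i^\pm$. Let $J_i$ be independent uniform signs, and add $\sum_{i\le L'}\psi_i^{J_i}$ to $\Lambda_0$.

By stability, the joint law of $J$ and of the resulting landscape, restricted to the ordinary ports and the first $L$ groups, does not depend on $L'\ge L$. Kolmogorov's extension theorem gives a pair $\omega=(\Lambda,J)$ with these marginals. Its law is invariant under permutations of the groups, and on the ordinary ports $\Lambda$ has the law of $\Lambda_0$. Stability also gives the following property.

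$(\mathrm S)$ Let $\chi$ be a block on the ordinary ports and the first $L$ groups, which may depend on $J_1,\dots,J_L$. Then $(\Lambda^\chi,J)$, restricted to the later groups and the unused ordinary ports, is a relabelled copy of $\omega$.

For a finite set $D$ of groups, let $J^D$ be $J$ with the signs in $D$ reversed, and put
$$\varphi_D=\sum_{i\in D}(\psi_i^{-J_i}-\psi_i^{J_i}),\qquad c_D=\Lambda(\varphi_D),\qquad\tau_D\omega=(\Lambda^{\varphi_D},J^D).$$
The maps $\tau_D$ preserve the measure, and
$$\tau_D\tau_{D'}=\tau_{D\triangle D'},\qquad c_{D\triangle D'}=c_D+c_{D'}\circ\tau_D .$$

Let $\mathcal I_A$ be the σ-field of events invariant under $\tau_D$ for all finite $D\subset A$. Put $\mathcal I=\mathcal I_{\mathbb N}$ and $\mathcal J_L=\mathcal I_{(L,\infty)}$. For finite $A$, conditioning on $\mathcal I_A$ is the same as averaging over $D\subset A$.

Call $X$ *symmetric* if it is invariant under finite permutations of the groups. For bounded symmetric $X$, the norm $\|\mathbb E[X|\mathcal I_A]\|_2$ depends only on $|A|$. Reverse martingale convergence therefore gives
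$$\mathbb E[X|\mathcal I_A]\to\mathbb E[X|\mathcal I]\ \text{ in }L^2\text{ as }|A|\to\infty,\qquad\mathbb E[X\circ\tau_D|\mathcal J_L]=\mathbb E[X|\mathcal I].\tag{5.5}$$

For $\chi$ as in $(\mathrm S)$, define $\xi(\chi)=\mathbb E[\Lambda(\chi)|\mathcal J_L]$. If $\chi$ uses only ordinary ports, this equals $\mathbb E[\Lambda(\chi)|\mathcal I]$. Part (a) follows.

**Step 2: the dichotomy.** We use the argument that a tight cocycle is a coboundary; compare Moore and Schmidt (1980). The maps $(\omega,x)\mapsto(\tau_D\omega,x-c_D)$ form an action that preserves $\mathbb P\otimes dx$. Hence the functions
$$\Phi_L(\omega,x)=2^{-L}\sum_{D\subset[L]}e^{-(x-c_D)^2}$$
are the projections of $e^{-x^2}$ onto a decreasing sequence of subspaces of $L^2$. They converge to an invariant function $\Phi\ge0$ with $\int\Phi\,dx\le\sqrt\pi$.

The event $\mathcal R=\{\Phi(\omega,\cdot)=0\}$ is symmetric and belongs to $\mathcal I$. On $\mathcal R$ we have $\int\Phi_Le^{-x^2}dx\to0$. So there $|c_D|\to\infty$ in probability, when $D$ is a uniform subset of a set whose size tends to infinity. We put $\beta=0$ on $\mathcal R$.

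Off $\mathcal R$, let $-B$ be the smallest median of the measure $\Phi(\omega,x)\,dx$. Then $B$ is symmetric and
$$c_D=B\circ\tau_D-B .$$
In particular, the variables $c_D$ are tight off $\mathcal R$.

For $\chi$ as in $(\mathrm S)$ and $D\subset(L,\infty)$, the cocycle of $\Lambda^\chi$ is
$$c_D^\chi=c_D+\Lambda(\chi)\circ\tau_D-\Lambda(\chi).$$
It differs from $c_D$ by a bounded amount, so it diverges on the same event $\mathcal R$. Off $\mathcal R$ it equals $B^\chi\circ\tau_D-B^\chi$, where $B^\chi=B+\Lambda(\chi)$.

Steps 3 and 4 take place off $\mathcal R$. Let $\Psi$ be the conditional distribution function of $B$ given $\mathcal I$, and let $\Psi^\chi$ be that of $B^\chi$ given $\mathcal J_L$. As $L'\to\infty$, the empirical law of $(c^\chi_D)_{D\subset(L,L']}$ converges to a translate of $\Psi^\chi$. The class $[\Psi]$ is obtained from $\omega$ in the same way. By $(\mathrm S)$,
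$$[\Psi^\chi]\text{ has the same law as }[\Psi].\tag{5.6}$$

**Step 3: the Gumbel law.** Fix $w_1,\dots,w_k$ and $m\ge1$. Let $D_{ab}$, for $a\le k$ and $b\le m$, be independent uniform subsets of $[L]$. Take $\chi=\max_{a,b}(w_a+\varphi_{D_{ab}})$. Then
$$\Psi^\chi(x)=\mathbb P\bigl[B\circ\tau_{D_{ab}}\le x-w_a\text{ for all }a,b\bigm|\mathcal J_L\bigr].$$

Let $x$ be $\mathcal I$-measurable. The mean of $\Psi^\chi(x)$ over the sets $D_{ab}$ is
$$\mathbb E\Bigl[\prod_a\mathbb P[B\le x-w_a\mid\mathcal I_{[L]}]^m\Bigm|\mathcal J_L\Bigr].$$
As $L\to\infty$, it converges in $L^2$ to $\Psi_m(x):=\prod_a\Psi(x-w_a)^m$.

By (5.5), changing one set $D_{ab}$ changes $\Psi^\chi(x)$ by at most $1-\Psi(x-w_a)$. By the Efron–Stein inequality, the variance of $\Psi^\chi(x)$ over the sets is at most
$$m\sum_a(1-\Psi(x-w_a))^2\le m^{-1}(\log\Psi_m(x))^2 .$$
This variance is also at most the mean. Hence
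$$\limsup_{L\to\infty}\mathbb E\bigl(\Psi^\chi(x)-\Psi_m(x)\bigr)^2\le\sup_{0<t\le1}\min\{t,\,m^{-1}\log^2t\},$$
and the right side tends to zero as $m\to\infty$.

Take for $x$ the $j/M$-quantiles of $\Psi_m$, and these quantiles minus $1/M$, with $M$ large. We find that the Lévy distance between $\Psi^\chi$ and $\Psi_m$ tends to zero in probability, as $L\to\infty$ and then $m\to\infty$. By (5.6), $[\Psi_m]\to[\Psi]$ in law.

The case $k=1$ gives $[\Psi^m]\to[\Psi]$. The map $[\Psi]\mapsto[\prod_a\Psi(\cdot-w_a)]$ is continuous and sends $[\Psi^m]$ to $[\Psi_m]$, so it preserves the law of $[\Psi]$. Lemma 5.4 now defines $\beta$ off $\mathcal R$, with $\beta=\infty$ in the degenerate case.

By (5.6), every $\Psi^\chi$ is also Gumbel or degenerate. Since $B^\chi-B$ is bounded, it has the same parameter $\beta$. Comparing conditional means,
$$\Psi^\chi=\Psi(\cdot-\xi(\chi)).\tag{5.7}$$
On $\{\beta=\infty\}$ this says that $\Lambda(\chi)=\xi(\chi)$.

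If $\psi$ uses only ordinary ports, then $B^{\psi+\varphi_D}=B^\psi\circ\tau_D$. So (5.5) and (5.7) give
$$\xi(\psi+\varphi_D)=\xi(\psi).\tag{5.8}$$

To prove (c), place $\psi^\pm$ on ordinary ports. Adding $\psi^+$, and declaring its ports to be the first group, turns $\omega$ into a copy of $\omega$ conditioned on $J_1=+1$. Under this identification $\mathcal R$ is preserved, and $\xi(\psi^-)-\xi(\psi^+)$ becomes $\xi(\varphi_{\{1\}})$. This vanishes by (5.8). The second part of (c) follows because $\Lambda=\xi$ on $\{\beta=\infty\}$.

**Step 4: formula (3.5) off $\mathcal R$.** Let $D_a$, $a\le r$, be independent uniform subsets of the intervals $((a-1)L,aL]$. Put
$$D_g=\bigcup_{a:\,g_a=-1}D_a,\qquad\chi_g=\psi_g+\varphi_{D_g}.$$
By (3.2), the expectation on the left of (3.5) equals
$$\mathbb E\bigl[\Lambda(\max_g\chi_g)-\Lambda(\max_g\varphi_{D_g})\bigr].\tag{5.9}$$
The integrand is bounded uniformly in $L$. On $\{\beta=\infty\}$ it equals $\max_g\xi(\psi_g)$, by (5.8).

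On $\{0<\beta<\infty\}$, put
$$Z(\chi)=e^{\beta\xi(\chi)}=\lim_{x\to\infty}\frac{1-\Psi^\chi(x)}{1-\Psi(x)} .$$
Since $B^{\chi\vee\chi'}=B^\chi\vee B^{\chi'}$, the Bonferroni inequalities and (5.8) give
$$0\le\sum_gZ(\psi_g)-Z(\max_g\chi_g)\le\sum_{\{g,g'\}}\bigl[Z(\psi_g)+Z(\psi_{g'})-Z(\chi_g\vee\chi_{g'})\bigr].$$
The last sum is over pairs of distinct patterns, and each of its terms is non-negative.

We show that each term tends to zero in probability. Let $\Psi(x_0)=1/e$ and $X_g=1\{B^{\psi_g}\le x_0\}$. By (5.7),
$$e^{-Z(\chi_g\vee\chi_{g'})}=\mathbb E\bigl[(X_g\circ\tau_{D_g})(X_{g'}\circ\tau_{D_{g'}})\bigm|\mathcal J_{rL}\bigr].$$
Some $D_a$ enters exactly one of $D_g$ and $D_{g'}$. Average over that set first and use (5.5). On the event under consideration, the expectation of the last display then converges to that of $e^{-Z(\psi_g)-Z(\psi_{g'})}$. The latter variable is a pointwise lower bound, so the difference tends to zero in probability.

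Hence
$$\xi(\max_g\chi_g)\to\beta^{-1}\log\sum_ge^{\beta\xi(\psi_g)}$$
in probability. Taking all $\psi_g=0$ gives $\xi(\max_g\varphi_{D_g})\to\beta^{-1}\log2^r$. Conditioning (5.9) on $\mathcal J_{rL}$ and using bounded convergence gives the required contribution.

**Step 5: formula (3.5) on $\mathcal R$.** For $g\ne g'$, the difference
$$c_{D_{g'}}-c_{D_g}=c_{D_g\triangle D_{g'}}\circ\tau_{D_g}$$
diverges in absolute value, in probability. Let $E_g$ be the event that $\mathcal R$ occurs and $g$ is the unique maximiser of $c_{D_g}$. Let $E_+$ be this event for the all-plus pattern. The cocycle identity gives $1_{E_g}=1_{E_+}\circ\tau_{D_g}$. So the contribution of $\mathcal R$ to (5.9) is
$$\sum_g\mathbb E\bigl[1_{E_g}\,\Lambda(\psi_g)\circ\tau_{D_g}\bigr]+o(1)=\sum_g\mathbb E[1_{E_+}\Lambda(\psi_g)]+o(1).$$
If all $\psi_g$ equal $\psi$, then by $(\mathrm S)$ this contribution is exactly $\mathbb E[1_{\mathcal R}\Lambda(\psi)]=\mathbb E[1_{\mathcal R}\xi(\psi)]$. Therefore $\mathbb E[1_{E_+}\Lambda(\psi)]\to2^{-r}\mathbb E[1_{\mathcal R}\xi(\psi)]$ for every $\psi$. This completes the proof. ∎

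### 5.4. Normal approximation

*Proof of Theorem 2.5.* Let $Y_n$ first be a weight. By symmetry we may place $T$ on vertices of $I_n$. Let $\mathsf C$ be the union of their components in $\Gamma_n$, with these vertices marked.

By Lemma 5.2, with high probability the components are distinct trees, and the isomorphism class of $\mathsf C$ converges in law. In that case $\mathsf C+T$ is a gadget. Given $\mathsf C$, the instance is a relabelling of $G_n+\iota\mathsf C$ conditioned on $A_\iota$.

By insensitivity, (3.3) and Theorem 4.1, every subsequence has a further subsequence along which
$$\mathbb E[Y_n\{F(G_n+T)-F(G_n)\}]\to\mathbb E\bigl[\ell^*(h_{\mathsf C+T})-\ell^*(h_{\mathsf C})\bigr]=:b(T).$$
The limit depends neither on the weight nor on the subsequence.

A bounded insensitive sequence is a linear combination, with bounded coefficients, of two weights. For a general insensitive sequence, truncation at $\pm M$ changes both terms of the theorem by $O(1/M)$. ∎

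Put $a_S=\mathbb E\nabla_SF(G_n)$. For a forest $T$, the difference $\nabla_TF$ is an alternating sum of the increments $F(G+R)-F(G)$ over $R\subset T$. Hence, for some number $a(T)$ and every insensitive $Y_n$,
$$a_T\to a(T),\qquad\mathbb E[Y_n\nabla_TF]-a(T)\,\mathbb EY_n\to0.\tag{5.10}$$

*Proof of Theorem 2.1.* By the Mecke formula, $\mathbb E\nabla_eU(G_n)$ is the derivative of $\mathbb EU(G_n)/n$ with respect to the density, evaluated at $\alpha_n$. By (5.10), it converges for every sequence $\alpha_n\to\alpha$, and the limit depends only on $\alpha$. So these derivatives converge locally uniformly to a continuous function, which must be $u'$. ∎

*Proof of Theorem 2.2.* We use the orthogonal expansion in Charlier polynomials (Last and Penrose, 2018),
$$F(G_n)=\sum_Sa_SQ_S,\qquad\mathbb EQ_S^2=w(S):=\prod_e\frac{\mu_n^{S_e}}{S_e!},$$
where $S$ runs over the finite multisets of constraints. If $S$ has no repetitions, then $Q_S=\prod_{e\in S}(\eta_e-\mu_n)$. Moreover $\nabla_eQ_S=Q_{S-e}$ if $e\in S$, and $\nabla_eQ_S=0$ otherwise. Since $|\nabla_RF|\le2^{|R|}$ and $|\nabla_eF|\le1$,
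$$\sum_S|S|\,a_S^2\,w(S)\le\alpha_nn,\qquad\sum_Sa_{R+S}^2\,w(S)\le4^{|R|}.\tag{5.11}$$

**Step 1: only trees contribute.** Fix $k$. By (5.11), the terms with $|S|>k$ have total variance at most $\alpha_nn/k$.

Connected multisets with $j$ constraints and $p$ vertices have total weight $O(n^{p-(K-1)j})$. This is $O(n)$ for trees and $O(1)$ otherwise. By the second bound in (5.11), the terms with $|S|\le k$ that have a component which is not a tree contribute $O(1)$ to the variance.

It remains to treat the forests isomorphic to a disjoint union $T\sqcup T'$, where $T$ is a tree and $T'$ is a non-empty forest. Let $\bar a_n$ be their common coefficient. Let $w'$ be the total weight of the sets isomorphic to $T'$, and put
$$Y_n=(w')^{-1/2}\sum_{S\cong T'}Q_S .$$
This variable is invariant under permutations and has mean $0$ and variance $1$. The sets isomorphic to a non-empty forest $R$ have total weight of order at least $n$. By symmetry it follows that
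$$\mathbb E(\nabla_RY_n)^2=(w')^{-1}\sum_{S\cong T',\,S\supset R}w(S\setminus R)=O(1/n).$$
So $Y_n$ is insensitive, and (5.10) gives
$$(w')^{-1/2}\sum_{S\cong T'}w(S)\,a_{T+S}=\mathbb E[Y_n\nabla_TF]\to0 .$$

The sets $S$ that share a vertex with $T$ have total weight $O(w'/n)$. By the Cauchy–Schwarz inequality and (5.11), they contribute $O(n^{-1/2})$. The other sets contribute $(1+o(1))(w')^{1/2}\bar a_n$. Hence $w'\bar a_n^2\to0$, and the forests of this type contribute $O(nw'\bar a_n^2)=o(n)$ to the variance.

All single constraints with distinct vertices have the same coefficient, by sign symmetry, and it tends to $-u'(\alpha)$. We conclude that
$$F(G_n)-\mathbb EF(G_n)=-u'(\alpha)(M_n-\alpha_nn)+\sum_{S\text{ tree},\ 2\le|S|\le k}a_SQ_S+E_{n,k},\tag{5.12}$$
where $\limsup_n\mathbb EE_{n,k}^2/n\le\alpha/k$. The first two terms on the right are uncorrelated. The variance of the second, divided by $n$, tends to the part with $|T|\le k$ of
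$$\varsigma^2:=\sum_{T\text{ tree},\ |T|\ge2}\frac{(\alpha/|\Theta|)^{|T|}}{|\mathrm{Aut}\,T|}\,a(T)^2\le\alpha,$$
where the sum is over isomorphism classes.

**Step 2: Stein's method.** We use the bound of Barbour, Karoński and Ruciński (1989), which Chen and Röllin (2010, Section 3.2.2) derive from a Stein coupling. Let $X_i$ be centred, with $s^2=\operatorname{Var}\sum_iX_i>0$. Suppose that $X_i$ is independent of $(X_l)_{l\notin\mathcal A_i}$. For $j\in\mathcal A_i$, suppose that $(X_i,X_j)$ is independent of $(X_l)_{l\notin\mathcal B_{ij}}$, where $\mathcal B_{ij}\supset\mathcal A_i$. Then the Wasserstein distance between $s^{-1}\sum_iX_i$ and $\mathrm N(0,1)$ is at most
$$Cs^{-3}\sum_i\sum_{j\in\mathcal A_i}\sum_{l\in\mathcal B_{ij}}\bigl(\mathbb E|X_iX_jX_l|+\mathbb E|X_iX_j|\,\mathbb E|X_l|\bigr).$$

Apply this to a combination, with bounded coefficients, of the $Q_S$ over single constraints and trees with $|S|\le k$. Two indices are neighbours if they share a constraint. We have $\mathbb E|\eta_e-\mu_n|^j\le C\mu_n$ for $j\le3$. So the term indexed by $S,S',S''$ is at most $Cw(S\cup S'\cup S'')$.

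These unions are connected and have bounded size, and each arises from boundedly many triples. Hence the triple sum is $O(n)$. Every such combination is therefore asymptotically normal on the scale $\sqrt n$, possibly with variance zero. Part (i) follows from (5.12) and the Cramér–Wold device, by letting $n\to\infty$ and then $k\to\infty$.

**Step 3: a fixed number of constraints.** Take $\alpha_n=m_n/n$, and build both instances from one sequence of constraints that is independent of $M_n$. Then $U(G_{n,m_n})$ is independent of $M_n$, and
$$|U(G_{n,m_n})-U(G_n)|\le|M_n-m_n| .$$
Condition on $|M_n-m_n|\le\delta\sqrt n$, use (i), and let $\delta\downarrow0$. This gives
$$n^{-1/2}\bigl(U(G_{n,m_n})-\mathbb EU(G_n)\bigr)\to\varsigma Z_1 .$$
By (i) and the inequality above, the squares of these variables are uniformly integrable. Their first two moments therefore converge, which proves (ii).

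**Step 4: non-degeneracy.** If $u(\alpha)=0$, then $u'(\alpha)=0$. The Poincaré inequality then gives $\operatorname{Var}U(G_n)=o(n)$, so $\varsigma=0$.

Conversely, suppose that $\varsigma=0$, so that $a(T)=0$ for every tree with $|T|\ge2$. Let $e$ be a constraint with distinct vertices, and let $i$ be one of them. If $i$ is isolated in $G_n$, then $e$ can be satisfied at no cost. Conditioning the expansion $\nabla_eF=\sum_Sa_{e+S}Q_S$ on this event gives
$$0=\sum_S(-1)^{|S|}\,w(S)\,a_{e+S},$$
where the sum is over the multisets of constraints that contain $i$.

The terms with $|S|=j$ are bounded in total by $2^{j+1}(K\alpha_n)^j/j!$. Those for which $e+S$ is not a tree have vanishing total weight. Letting $n\to\infty$ leaves $a(e)=0$, that is, $u'(\alpha)=0$.

Finally, removing a constraint that an optimal configuration violates lowers $U$ by one. By the Mecke formula,
$$\alpha_nn\,\mathbb E\nabla_eU(G_n)=\mathbb E\sum_{e'\in G_n}\bigl\{U(G_n)-U(G_n-e')\bigr\}\ge\mathbb EU(G_n),$$
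where $e$ is now uniform. Hence $u(\alpha)\le\alpha u'(\alpha)=0$. ∎
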